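\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ve}{\varepsilon}
\newcommand{\HYP}[1]{\ensuremath{(H_{#1})}}

\title{Almost sure convergence of self-attracting diffusions\\ without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Brownian motion attracted by its own past converges almost surely to a random point. The result holds in every dimension for a large class of smooth potentials, which need not be convex or symmetric and may have finite range. We find the exact exponent of convergence and, in the non-degenerate case, the Gaussian fluctuations around the limit.
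\end{abstract}

\section{Introduction}

Let $B$ be a standard Brownian motion in $\R^d$, $d\ge1$, and let $(\cF_t)_{t\ge0}$ be its augmented filtration. Given a potential $W:\R^d\to\R$ and an exponent $\rho\ge0$, we study the equation
\begin{equation}\label{eq main}
\ud X_t=-t^{\rho}\Big(\int_0^t\nabla W(X_t-X_s)\,\ud s\Big)\ud t+\sqrt2\,\ud B_t,\qquad X_0=0 .
\end{equation}
The main case is $\rho=0$. This is the Brownian polymer of Durrett and Rogers \cite{DR}: each point of the past trajectory exerts a force on the particle, and these forces add up without normalisation. Attraction is expressed by the following assumption.

\medskip\noindent
\HYP{W}: $W$ is $C^\infty$, its derivatives of order at least two are bounded, $W(0)=0$, and $\inf_{|x|\ge r}W(x)>0$ for every $r>0$.

\medskip\noindent
The drift is then a Lipschitz functional of the path on bounded time intervals, so \eqref{eq main} has a unique strong solution. The problem treated here is whether the particle comes to rest, that is, whether $X_t$ has an almost sure limit. It is the continuous counterpart of the localisation problem for reinforced random walks, see the survey \cite{Pem}.

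We need a weak condition on the flatness of $W$ at the origin. For $u\ge0$, set $\fr(u):=\sup\{|x|:W(x)\le u\}$. Under \HYP{W}, $\fr$ is non-decreasing and $\fr(u)\to0$ as $u\to0$.

\medskip\noindent
\HYP{F}: $\displaystyle\int_0^{u_0}\frac{\fr(u)}{u\,|\log u|}\,\ud u<\infty$ for some $u_0\in(0,1)$.

\medskip\noindent
This holds as soon as $W(x)\ge\exp(-\exp(|x|^{-\theta}))$ near $0$ for some $\theta\in(0,1)$. When $\rho=0$, we also ask the interaction to be either short-range or confining.

\medskip\noindent
\HYP{S}: There are $W_\infty\in\R$ and $\gamma>d$ such that $W-W_\infty$ and each of its derivatives are $O(|x|^{-\gamma})$ at infinity.

\smallskip\noindent
\HYP{C}: There are $c,\alpha>0$ such that $W(x)\ge c|x|^\alpha$ for $|x|\ge1$.

\medskip
The problem goes back to Cranston and Le Jan \cite{CLJ}, who proved convergence for $\rho=0$, $d=1$ and $W$ proportional to $x^2$ or to $|x|$. Raimond \cite{R97} treated $W(x)=|x|$ in every dimension. In dimension one, Herrmann and Roynette \cite{HR} allowed an odd, bounded and monotone force that is not flatter than $\exp(-c|x|^{-k})$ at the origin, and Herrmann and Scheutzow \cite{HS} obtained rates. Gauthier \cite{Gau} proved convergence for $W=1-\cos$ and its analogue on spheres. Time-dependent gains were studied by Raimond \cite{R09}, for the empirical measure on a compact manifold, and by Chambeu and Kurtzmann \cite{CK}, for an interaction through the empirical mean.

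These convergence results for \eqref{eq main} concern either a convex potential on the line or one explicit potential. To the best of our knowledge, the problem has remained open for general potentials when $d\ge2$, and for forces of finite range even when $d=1$. Without convexity, the potential built by the trajectory may have many wells or long flat valleys, and there is no centre towards which the particle is pulled.

A related equation appears in the work of Chassagneux and Pag\`es \cite{CP} on the computation of invariant laws of McKean--Vlasov equations. With $\nu_t:=\frac1t\int_0^t\delta_{X_s}\ud s$, the drift in \eqref{eq main} reads $-t^{1+\rho}\,\nabla W*\nu_t(X_t)$. It is therefore the drift of a self-interacting diffusion in the sense of \cite{BLR,KK,DJL,CP}, multiplied by a growing gain. In \cite{CP}, such a process is compared with a diffusion in which the measure is frozen, and its long-time behaviour is reduced to a pseudo-Gr\"onwall inequality
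\begin{equation}\label{eq pg intro}
g(t)\le\frac\rho t\int_0^tg(s)\,\ud s+\psi(t).
\end{equation}
An inequality of the same form holds here with $g(t)=t^{\rho}\,W*\nu_t(X_t)$, and for $\rho>0$ we close it with the lemma of \cite{CP}. The exponent in \eqref{eq main} is then the coefficient in \eqref{eq pg intro}, and for $\rho=0$ the whole difficulty is to find a small $\psi$. We also use the synchronous coupling of \cite{CP} to identify the fluctuations.

In \cite{CP}, inequality \eqref{eq pg intro} comes from a confluence assumption, which would amount here to convexity. We obtain it instead by freezing the \emph{terminal} potential and reversing time. The reversed particle erases the potential that the original one has built. The likelihood ratio of the two dynamics is the exponential of the quantity to be bounded, and the only cost is the number of bits needed to describe the terminal potential. Since this potential is smooth, the cost is much smaller than $t$ when the path stays in a small region.

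Several ingredients have a history. The likelihood ratio is a form of the fluctuation relation of Crooks \cite{Cro}, and an information cost appears in its version with feedback by Sagawa and Ueda \cite{SU}. A different time reversal is used for stationary self-repelling polymers in \cite{TTV}. We control the speed of the particle by the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Repeated attempts at building a trap are a standard device for reinforced walks, see \cite{PV}.

\medskip
Section \ref{se results} states the results and Section \ref{se examples} gives examples. The time reversal is carried out in Section \ref{se reversal}. Section \ref{se sad} turns it into pathwise estimates and treats short-range interactions. The theorems are proved in Section \ref{se proofs}, and the Appendix contains two elementary lemmas.

\subsection{Main results}\label{se results}

\begin{Theorem}[Almost sure convergence]\label{th conv}
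Assume \HYP{W} and \HYP{F}. If $\rho=0$, assume also \HYP{S} or \HYP{C}. Then $X_t$ converges almost surely to a random point $X_\infty\in\R^d$. Moreover, for every $\eta>0$,
\begin{equation}\label{eq th energy}
\int_0^tW(X_t-X_s)\,\ud s=O(t^\eta)\qquad\P\text{-a.s.}
\end{equation}
\end{Theorem}

\noindent The rate depends only on the behaviour of $W$ at the origin.

\begin{Theorem}[Almost sure rates]\label{th rate}
In the setting of Theorem \ref{th conv}, suppose that $W(x)\ge c|x|^p$ near $0$ for some $c>0$ and $p\ge2$.
\begin{enumerate}[i)]
\item For every $\eta>0$, $|X_t-X_\infty|=O(t^{-\frac1p+\eta})$ almost surely.
\item If moreover $\rho=0$ and $|\nabla W(x)|\le C|x|^{p-1}$ near $0$, then
\[
\limsup_{t\to\infty}\frac{\log|X_t-X_\infty|}{\log t}=-\frac1p\qquad\P\text{-a.s.}
\]
\end{enumerate}
\end{Theorem}

\noindent When the minimum of $W$ is non-degenerate, the fluctuations can be identified.

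\begin{Theorem}[Fluctuations]\label{th fluct}
In the setting of Theorem \ref{th conv}, suppose that $\rho=0$ and that $H:=\nabla^2W(0)$ is positive definite. Let $Y$ solve $\ud Y_t=-tHY_t\,\ud t+\sqrt2\,\ud B_t$, $Y_0=0$. Then, for every $\eta>0$,
\[
X_t-X_\infty=Y_t+O(t^{-1+\eta})\qquad\P\text{-a.s.}
\]
In particular, $\sqrt t\,(X_t-X_\infty)$ converges in law to $\mathcal N(0,H^{-1})$ and, for every unit eigenvector $v$ of $H$ with eigenvalue $\lambda$,
\[
\limsup_{t\to\infty}\sqrt{\frac t{\log t}}\;v\cdot(X_t-X_\infty)=\frac2{\sqrt\lambda}\qquad\P\text{-a.s.}
\]
\end{Theorem}

\paragraph{Comments:}
No lower bound on the strength of the interaction is needed. Under \HYP{S}, an arbitrarily weak attraction stops the particle, even in the dimensions where Brownian motion is transient. Condition \HYP{F} allows potentials that are much flatter than those of \cite{HR}. Periodic potentials are treated in Remark \ref{re periodic}.

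Some cases are not covered. We need smoothness, so our results do not contain those of \cite{CLJ,R97,HR} on irregular forces. For $\rho=0$, we leave open the tails that lie between \HYP{S} and \HYP{C}, such as a Coulomb tail. Finally, the origin has to be a global minimum of $W$, and not only a local one.

\subsection{Examples}\label{se examples}

In all these examples $\rho=0$ and $d$ is arbitrary.

\paragraph{Finite range}
Let $W=\ve(1-K)$, where $\ve>0$ and $K\in C_c^\infty(\R^d)$ has a unique and non-degenerate maximum $K(0)=1$. Then \HYP{S} holds and the three theorems apply, with $p=2$.

\paragraph{A partly repulsive force}
Let $W(x)=1+(5|x|^2-1)e^{-|x|^2}$. The particle is repelled by every point of its past at distance larger than $\sqrt{6/5}$. Still, \HYP{W} and \HYP{S} hold and $H=12I_d$, so the particle converges and $\sqrt{12t}\,(X_t-X_\infty)$ is asymptotically standard Gaussian.

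\paragraph{Confining potentials}
The potential $W(x)=\sqrt{1+|x|^2}-1$ satisfies \HYP{C} and has a bounded force. The potential $W(x)=|x|^4/(1+|x|^2)$ satisfies \HYP{C} and has a degenerate minimum. The exponents of convergence are $\frac12$ and $\frac14$ respectively.

\subsection{Notations}

$\bullet$ For $c\in\Z^d$, $K_c:=c+[-1,1]^d$. Two sites of $\Z^d$ are adjacent if they are at distance one for the supremum norm. The norm $\|f\|_{C^k(K)}$ is the largest supremum over $K$ of the derivatives of $f$ of order at most $k$.

\smallskip\noindent
$\bullet$ We write
\[
R_t:=\sup_{s\le t}|X_s|,\qquad e_t:=\int_0^tW(X_t-X_s)\,\ud s .
\]

\noindent
$\bullet$ The letter $C$ stands for a deterministic constant, whose value may vary and which depends only on $d$, $W$, $\rho$ and its subscripts. The symbols $O$ and $o$ refer to $t\to\infty$ along a fixed trajectory, so the implied constants are random. By \HYP{W}, $|\nabla W(x)|\le C|x|$ and $0\le W(x)\le C|x|^2$.

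\section{Time reversal}\label{se reversal}

We shall have to restart the process, so we allow an initial potential $U\in C^\infty(\R^d)$ whose derivatives of order at least two are bounded. With the convention $0^0=1$, let
\begin{equation}\label{eq with U}
\ud X_t=-\nabla V_t(X_t)\,\ud t+\sqrt2\,\ud B_t,\quad X_0=0,\qquad
V_t:=t^\rho\Big(U+\int_0^tW(\cdot-X_s)\,\ud s\Big).
\end{equation}
Equation \eqref{eq main} is the case $U=0$. We set
\begin{equation}\label{eq def Q}
\cE_t:=V_t(X_t),\qquad Q_t:=\cE_t-\cE_0-\rho\int_0^t\frac{\cE_s}s\,\ud s .
\end{equation}
Since $W(0)=0$, we have $(\partial_sV_s)(X_s)=\rho\,\cE_s/s$. It\^o's formula thus gives
\begin{equation}\label{eq ito}
Q_t=\int_0^t\nabla V_s(X_s)\cdot\ud X_s+\int_0^t\Delta V_s(X_s)\,\ud s .
\end{equation}
The aim of this section is to bound $Q_t$ from above at a fixed time $t>0$. Of \HYP{W}, only the regularity and the identity $W(0)=0$ are used, and the constants do not depend on $U$, $W$ or $t$.

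\subsection{A reversal inequality}

Let $G\in C^3(\R^d)$ be deterministic and bounded together with its derivatives. We think of $G$ as a guess for the terminal potential seen from the particle. The error of the guess is the random function $\varphi:=G(\cdot-X_t)-V_t$. Define
\begin{align*}
\cR_G&:=\sup_{s,u\le t}|\varphi(X_s)-\varphi(X_u)|+\int_0^t\big(|\Delta\varphi|+|\nabla V_s||\nabla\varphi|+|\nabla\varphi|^2\big)(X_s)\,\ud s,\\
\sqrt2\,\hat B^G_r&:=X_{t-r}-X_t+\int_{t-r}^t\big(\nabla V_s+(s/t)^\rho\nabla\varphi\big)(X_s)\,\ud s,\qquad r\in[0,t].
\end{align*}

\begin{Lemma}\label{le reversal}
For every Borel function $\Psi\ge0$ on $C([0,t],\R^d)$,
\[
\E\big[e^{Q_t-\cR_G}\,\Psi(\hat B^G)\big]\le\E\big[\Psi(B)\big].
\]
\end{Lemma}

\begin{proof}
{\sc Step 1} (\emph{Densities}). Let $\mathbb W$ be the law of $(\sqrt2B_s)_{s\le t}$. For a path $x$ with $x_0=0$ and a family of potentials $v=(v_s)_{s\le t}$, put
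\begin{align*}
q(v,x)&:=v_t(x_t)-v_0(x_0)-\int_0^t(\partial_sv_s)(x_s)\,\ud s,\\
D(v,x)&:=\exp\Big(-\tfrac12q(v,x)+\int_0^t\big(\tfrac12\Delta v_s-\tfrac14|\nabla v_s|^2\big)(x_s)\,\ud s\Big).
\end{align*}
We use two families. The first, $V^x$, is given by \eqref{eq with U} with $x$ in place of $X$, so that $q(V^X,X)=Q_t$. The second is defined from a path $y$ by
\[
\tilde V^y_r:=(1-r/t)^\rho\,G-(t-r)^\rho\int_0^rW(\cdot-y_u)\,\ud u,\qquad r\in[0,t].
\]
Let $\tilde X$ solve $\ud\tilde X_r=-\nabla\tilde V^{\tilde X}_r(\tilde X_r)\,\ud r+\sqrt2\,\ud B_r$ with $\tilde X_0=0$.

The drifts of $X$ and $\tilde X$ are non-anticipative Lipschitz functionals of the path, with linear growth. Girsanov's theorem therefore applies, by Bene\v s's criterion \cite[Corollary 3.5.16]{KS}. In both cases the density with respect to $\mathbb W$ is
\[
\exp\Big(-\tfrac12\int_0^t\nabla v_s(x_s)\cdot\ud x_s-\tfrac14\int_0^t|\nabla v_s(x_s)|^2\ud s\Big),
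\]
where $v$ is the relevant family. By It\^o's formula, the stochastic integral equals $q(v,x)-\int_0^t\Delta v_s(x_s)\ud s$. Hence $X$ has density $D(V^x,x)$ and $\tilde X$ has density $D(\tilde V^y,y)$. Both expressions make sense for every continuous path.

\smallskip\noindent
{\sc Step 2} (\emph{Reversal}). The map $(\Theta x)_r:=x_{t-r}-x_t$ preserves $\mathbb W$. Fix $x$, and let $y=\Theta x$ and $\varphi=G(\cdot-x_t)-V_t^x$. For $s\in[0,t]$,
\begin{equation}\label{eq erase}
\tilde V^y_{t-s}(\cdot-x_t)=(s/t)^\rho G(\cdot-x_t)-s^\rho\int_s^tW(\cdot-x_u)\,\ud u=V_s^x+\varphi_s,
\end{equation}
where $\varphi_s:=(s/t)^\rho\varphi$. The functional $q$ is linear in the potentials and changes sign when time is reversed. Therefore
\[
q(\tilde V^y,y)=-q(V^x,x)-q((\varphi_s),x).
\]
The last term is the difference between $\varphi(x_t)$ and an average of the values $\varphi(x_s)$, $s\le t$. It follows that
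\begin{align*}
\log\frac{D(\tilde V^y,y)}{D(V^x,x)}
&=q(V^x,x)+\tfrac12q((\varphi_s),x)\\
&\quad+\int_0^t\big(\tfrac12\Delta\varphi_s-\tfrac12\nabla V^x_s\cdot\nabla\varphi_s-\tfrac14|\nabla\varphi_s|^2\big)(x_s)\,\ud s\\
&\ge q(V^x,x)-\cR_G(x).
\end{align*}
Define $\beta(y)$ by $\sqrt2\,\beta(y)_r=y_r+\int_0^r\nabla\tilde V_u^y(y_u)\ud u$. Then $\beta(\tilde X)=B$, and \eqref{eq erase} shows that $\beta(\Theta X)=\hat B^G$. Consequently
\begin{align*}
\E\big[e^{Q_t-\cR_G}\Psi(\hat B^G)\big]
&\le\int D(\tilde V^{\Theta x},\Theta x)\,\Psi(\beta(\Theta x))\,\mathbb W(\ud x)\\
&=\int D(\tilde V^y,y)\,\Psi(\beta(y))\,\mathbb W(\ud y)=\E[\Psi(B)].\qedhere
\end{align*}
\end{proof}

\subsection{Discretisation of the terminal potential}

We now build a countable family of guesses that is rich enough for every trajectory. Fix $\ve\in(0,1)$ and an integer $k=k(\ve)$ such that $k\ge2+3d/\ve$.

By the theorem of Kolmogorov and Tikhomirov \cite{KT}, the ball of radius $A$ of $C^k(K_0)$ contains, for $0<h\le A$, an $h$-net for the supremum norm with at most $\exp(C_k(A/h)^{d/k})$ elements. Recall also that $\|f\|_{C^2}\le C_k\|f\|_\infty^{1-2/k}\|f\|_{C^k}^{2/k}$ on $K_0$. We take for $h/A$ a small multiple of $A^{-3k/(k-2)}$. For each integer $A\ge2$, this gives a subset $\mathcal N_A$ of the ball which is $A^{-2}$-dense in it for the norm of $C^2(K_0)$ and satisfies
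\begin{equation}\label{eq entropy}
\log\#\mathcal N_A\le C_\ve A^{3d/(k-2)}\le C_\ve A^\ve .
\end{equation}

Fix $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{c\in\Z^d}\chi(\cdot-c)=1$. A \emph{code} $\fg$ consists of a finite connected set $\cC\subset\Z^d$ containing $0$ and, for each $c\in\cC$, an integer $A_c\ge2$ and a function $g_c\in\mathcal N_{A_c}$. Its size and its guess are
\[
|\fg|:=\sum_{c\in\cC}A_c^\ve,\qquad G=G(\fg):=\sum_{c\in\cC}(\chi g_c)(\cdot-c).
\]

On the side of the trajectory, let
\[
\cC_t:=\{c\in\Z^d:X_s-X_t\in K_c\text{ for some }s\le t\},\qquad n_t:=\#\cC_t .
\]
The set $\cC_t$ contains $0$, and it is connected because the path is continuous. Let $\ell_c$ be the time spent by $(X_s-X_t)_{s\le t}$ in $K_c$. A family of integers $A_c\ge2$, $c\in\cC_t$, is called \emph{admissible} if there is $\kappa\in\R$ such that, for all $c\in\cC_t$,
\begin{equation}\label{eq admissible}
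\|V_t(X_t+\cdot)-\kappa\|_{C^k(K_c)}\le A_c,\qquad
\sup_{s\le t}\,\sup_{K_c}|\nabla V_s(X_t+\cdot)|\le A_c,\qquad\ell_c\le A_c .
\end{equation}

\begin{Lemma}\label{le codes}
\begin{enumerate}[(a)]
\item There is $L=L(d,\ve)$ such that $\sum_\fg e^{-L|\fg|}\le1$.
\item There is $C_0=C_0(d)$ with the following property. For every admissible family $(A_c)$, some code with the set $\cC_t$ and these integers $A_c$ satisfies
\[
\cR_G\le C_0\,n_t,\qquad\int_0^t|\nabla\varphi(X_s)|\,\ud s\le C_0\,t\max_cA_c^{-2}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
$(a)$ The graph on $\Z^d$ has bounded degree, so at most $e^{Cn}$ connected sets of cardinality $n$ contain $0$. By \eqref{eq entropy},
\[
\sum_\fg e^{-L|\fg|}\le\sum_{n\ge1}\Big(e^C\sum_{A\ge2}e^{-(L-C_\ve)A^\ve}\Big)^n .
\]
The bracket is at most $\frac12$ when $L$ is large.

\smallskip\noindent
$(b)$ Put $f:=V_t(X_t+\cdot)-\kappa$. For $c\in\cC_t$, choose $g_c\in\mathcal N_{A_c}$ within $A_c^{-2}$ of $f(c+\cdot)$ in $C^2(K_0)$. Let $s\le t$ and $y=X_s-X_t$. The functions $\chi(\cdot-c)$ with $c\notin\cC_t$ vanish near $y$. Hence, in a neighbourhood of $y$,
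\[
G-f=\sum_{c\in\cC_t}\chi(\cdot-c)\,\big(g_c(\cdot-c)-f\big).
\]
Since $\varphi+\kappa=(G-f)(\cdot-X_t)$, we get
\[
\big(|\varphi+\kappa|+|\nabla\varphi|+|\Delta\varphi|\big)(X_s)\le C\sum_{c:\,y\in K_c}A_c^{-2}.
\]
This sum has at most $3^d$ terms, which gives the second bound. With \eqref{eq admissible}, it also gives
\[
\cR_G\le C+C\sum_{c\in\cC_t}\ell_c(1+A_c)A_c^{-2}\le Cn_t .\qedhere
\]
\end{proof}

\subsection{Energy estimates at a fixed time}

The first estimate is useful when few cubes are visited.

\begin{Proposition}\label{pr energy}
There is a random variable $\Xi_t>0$ with $\E[\Xi_t]\le1$ such that, for every admissible family $(A_c)$,
\[
Q_t\le C_\ve\sum_{c\in\cC_t}A_c^\ve+\log\Xi_t .
\]
\end{Proposition}

\begin{proof}
Set $\Xi_t:=\sum_\fg\exp(Q_t-\cR_{G(\fg)}-L|\fg|)$. Lemma \ref{le reversal} with $\Psi=1$ and Lemma \ref{le codes}$(a)$ give $\E[\Xi_t]\le1$. Keep only the code of Lemma \ref{le codes}$(b)$ in the sum. Then $Q_t\le C_0n_t+L|\fg|+\log\Xi_t$, and $n_t\le|\fg|$.
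\end{proof}

The second estimate does not involve $n_t$. Indeed, visiting many cubes is unlikely for the forward dynamics or for the reversed one.

\begin{Proposition}\label{pr speed}
Let $t\ge1$, and let $A\ge2$ be an integer with $A^2\ge2C_0t$. There is a random variable $\Xi'_t>0$ with $\E[\Xi_t']\le1$ such that
\[
Q_t\le C_\ve\,tA^{2\ve}+2\log\Xi'_t
\]
whenever the constant family $A_c=A$ is admissible.
\end{Proposition}

\begin{proof}
For a path $\beta$ on $[0,t]$, let $m(\beta)$ be the largest number of non-overlapping intervals over each of which the increment of $\beta$ has norm at least $\frac12$.

Suppose that the constant family is admissible, and take the code of Lemma \ref{le codes}$(b)$. For $0\le u<v\le t$, equation \eqref{eq with U} and the definition of $\hat B^G$ give
\[
2(X_v-X_u)=\sqrt2\,(B_v-B_u)-\sqrt2\,(\hat B^G_{t-u}-\hat B^G_{t-v})+\int_u^v(s/t)^\rho\nabla\varphi(X_s)\,\ud s .
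\]
The last integral has norm at most $\frac12$. So, if $|X_v-X_u|\ge1$, one of the two other increments has norm at least $\frac12$. Cut the path of $X$ at the successive times when it has moved by one. We see that it is covered by $1+m(B)+m(\hat B^G)$ closed unit balls, and thus
\[
n_t\le C\big(1+m(B)+m(\hat B^G)\big).
\]
For a deterministic $\lambda=C_\ve A^\ve\ge1$, we therefore have
\begin{equation}\label{eq cost speed}
\cR_G+L|\fg|\le\lambda\big(1+m(B)+m(\hat B^G)\big).
\end{equation}
Let $\Psi(\beta):=e^{\lambda m(\beta)}/\E[e^{\lambda m(B)}]$ and define $\Xi'_t>0$ by
\[
(\Xi_t')^2:=\Psi(B)\sum_\fg e^{Q_t-\cR_{G(\fg)}-L|\fg|}\,\Psi(\hat B^{G(\fg)}).
\]
By Lemmas \ref{le reversal} and \ref{le codes}$(a)$, the sum has mean at most one. The Cauchy--Schwarz inequality then yields $\E[\Xi'_t]\le1$. Keeping one code and using \eqref{eq cost speed}, we obtain
\[
Q_t\le\lambda+2\log\E[e^{\lambda m(B)}]+2\log\Xi'_t .
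\]
Lemma \ref{le brownian}$(a)$ bounds the middle term by $C\lambda^2t$.
\end{proof}

\section{Pathwise estimates}\label{se sad}

From now on \HYP{W} is in force, and $U=0$ except in Lemma \ref{le trap}. Thus $\cE_t=t^\rho e_t\ge0$. By \eqref{eq def Q}, the function $g(t)=\cE_t/t$ satisfies
\[
g(t)=\frac\rho t\int_0^tg(s)\,\ud s+\frac{Q_t}t,
\]
which is of the form \eqref{eq pg intro}. Lemma \ref{le gronwall} shows that, for $a>0$,
\begin{equation}\label{eq close}
Q_t^+=O(t^a)\quad\Longrightarrow\quad
\begin{cases}\cE_t=O(t^a)&\text{if }a>\rho,\\ \cE_t=O(t^\rho\log t)&\text{if }a\le\rho.\end{cases}
\end{equation}

\subsection{Basic properties}

\subsubsection{Polynomial bounds}

The next lemma lets us pass from fixed times to all times.

\begin{Lemma}\label{le poly}
Almost surely, $R_t\le t^{2+\rho}$ for all large $t$. Moreover, there is an integer $q=q(\rho)\ge2$ such that, with $t_j:=j^{1/q}$, almost surely for all large $j$,
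\[
|Q_t-Q_{t_j}|\le1,\qquad t\in[t_j,t_{j+1}].
\]
\end{Lemma}

\begin{proof}
Let $I_t:=\int_0^t|\nabla V_s(X_s)|^2\ud s$ and $M_t:=\sqrt2\int_0^t\nabla V_s(X_s)\cdot\ud B_s$. Since $\langle M\rangle=2I$, the process $\exp(\frac12M-\frac14I)$ is a positive supermartingale. Hence $\sup_t(M_t-\frac12I_t)<\infty$ almost surely. As $|\Delta V_s|\le Cs^{1+\rho}$, formula \eqref{eq ito} gives
\[
Q_t+\tfrac12I_t\le O(t^{2+\rho}).
\]
By \eqref{eq close}, $\cE_t=O(t^{2+\rho})$. Then \eqref{eq def Q} gives $-Q_t\le O(t^{2+\rho})$, so $I_t=O(t^{2+\rho})$. Finally,
\[
R_t\le\sqrt{tI_t}+\sqrt2\sup_{s\le t}|B_s|=O(t^{(3+\rho)/2}),
\]
which proves the first claim.

Put $b:=5+3\rho$ and $h_j:=t_{j+1}-t_j\le t_j^{1-q}$. For large $j$ and $s\in[t_j,t_{j+1}]$, the quantities $|\nabla V_s|$, $|\partial_sV_s|$ and $V_s/s$ are at most $t_j^b$ on the ball of radius $R_{t_{j+1}}$. By Lemma \ref{le brownian}$(b)$, for large $j$ and $t\in[t_j,t_{j+1}]$, we thus have $|X_t-X_{t_j}|\le t_j^bh_j+\sqrt2\,h_j^{1/3}$ and
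\[
|Q_t-Q_{t_j}|\le t_j^b\big(|X_t-X_{t_j}|+(1+\rho)h_j\big)\le Ct_j^{2b}h_j^{1/3}.
\]
This tends to zero if $q>1+6b$.
\end{proof}

\subsubsection{Energy bounds}

For $c\in\Z^d$, let $S_c$ be the hitting time of $K_c$ by $X$, and let $N_t:=\#\{c:S_c\le t\}$. Note that $n_t\le5^dN_t$. Under \HYP{S}, we also use
\[
F_t(x):=\int_0^t(1+|x-X_s|)^{-\gamma}\,\ud s .
\]
Since $\gamma>d$,
\begin{equation}\label{eq sum F}
\sum_{c\in\Z^d}F_t(x+c)\le Ct,\qquad x\in\R^d .
\end{equation}
If $\rho=0$, then \HYP{S} also gives, for $s\le t$ and all $k$,
\begin{equation}\label{eq field F}
\|V_s(x+\cdot)-sW_\infty\|_{C^k([-4,4]^d)}\le C_kF_t(x).
\end{equation}

\begin{Proposition}\label{pr pathwise}
Let $\eta>0$. Almost surely, the following bounds hold for all large $t$.
\begin{enumerate}[(a)]
\item $Q_t\le t^{1+\eta}$.
\item $Q_t\le(1+R_t)^d\,t^\eta$.
\item If $\rho=0$ and \HYP{S} holds, $e_t\le C\big(N_t+\sqrt{tN_t}+\log t\big)$.
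\end{enumerate}
\end{Proposition}

\begin{proof}
The right-hand sides are non-decreasing in $t$. By Lemma \ref{le poly}, it is enough to prove the bounds at the times $t_j$, with $\eta/2$ in place of $\eta$. By Markov's inequality and the Borel--Cantelli lemma, the variables $\Xi_{t_j}$ and $\Xi'_{t_j}$ of Section \ref{se reversal} are at most $j^2=t_j^{2q}$ for large $j$. Their logarithms are thus at most $2q\log t_j$.

If $R_t\le t^{2+\rho}$, the three quantities in \eqref{eq admissible}, with $\kappa=0$, are at most $C_kt^{1+\rho}(1+R_t)^2\le C_kt^{5+3\rho}$. So the constant family $A=\lceil t^{6+3\rho}\rceil$ is admissible for large $t$. Choose $\ve$ such that $2\ve(6+3\rho)<\eta/2$. Then $(a)$ follows from Proposition \ref{pr speed}. Claim $(b)$ follows from Proposition \ref{pr energy}, because $n_t\le C(1+R_t)^d$.

For $(c)$, we have $Q_t=e_t$ and we take $\ve=\frac12$. By \eqref{eq field F} and the bound $\ell_c\le CF_t(X_t+c)$, the family $A_c=\lceil2+CF_t(X_t+c)\rceil$ is admissible, with $\kappa=tW_\infty$. The Cauchy--Schwarz inequality and \eqref{eq sum F} give
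\[
\sum_{c\in\cC_t}A_c^{1/2}\le C\big(n_t+\sqrt{tn_t}\big),
\]
and we apply Proposition \ref{pr energy}.
\end{proof}

\subsubsection{From energy to localisation}

The following lemma is deterministic. For $T>1$, set
\[
\mathfrak S(T):=2\sum_{j\ge0}\fr\big(2\,T_j^{-1/6}\big),\qquad T_j:=T^{(5/4)^j}.
\]

\begin{Lemma}\label{le local}
\begin{enumerate}[(a)]
\item For $0<t\le t'$, $\ |X_{t'}-X_t|\le2\,\fr\big((e_t+e_{t'})/t\big)$.
\item If $T>1$ and $e_t\le t^{2/3}$ for all $t\in[T,T']$, then $|X_{T'}-X_T|\le\mathfrak S(T)$.
\item Under \HYP{F}, $\mathfrak S(T)\to0$ as $T\to\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(a)$ Since $W\ge0$,
\[
\int_0^t\big(W(X_t-X_s)+W(X_{t'}-X_s)\big)\ud s\le e_t+e_{t'} .
\]
For some $s\le t$, both terms in the integrand are therefore at most $u=(e_t+e_{t'})/t$. Both $X_t$ and $X_{t'}$ lie within $\fr(u)$ of $X_s$.

\smallskip\noindent
$(b)$ If $T_j\le t'\le\min(T_{j+1},T')$, then $e_{T_j}+e_{t'}\le2T_j^{5/6}$. By $(a)$, $|X_{t'}-X_{T_j}|\le2\fr(2T_j^{-1/6})$. It remains to sum over $j$.

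\smallskip\noindent
$(c)$ Let $y_j:=\frac1{12}(5/4)^j\log T$ for $j\ge-1$. If $T^{1/12}\ge2$, then $2T_j^{-1/6}\le e^{-y_j}$ for $j\ge0$. By monotonicity,
\[
\fr(e^{-y_j})\log\tfrac54\le\int_{y_{j-1}}^{y_j}\fr(e^{-y})\,\frac{\ud y}y .
\]
Hence $\mathfrak S(T)\le C\int_0^{T^{-1/15}}\frac{\fr(u)}{u|\log u|}\ud u$.
\end{proof}

\subsection{Trapping for short-range interactions}

In this section $\rho=0$, \HYP{F} holds, and $k=k(\frac12)$. We first show that the particle can be trapped whenever the potential around it is moderate.

\begin{Lemma}\label{le trap}
For every $M\ge1$ there is $p_M>0$ such that, if $\|U\|_{C^k([-3,3]^d)}\le M$, the solution of \eqref{eq with U} satisfies
\[
\P\Big(\sup_{t\ge0}|X_t|\le1\Big)\ge p_M .
\]
\end{Lemma}

\begin{proof}
Let $T$ be a large integer, to be chosen in terms of $M$, $W$ and $d$ only.

\smallskip\noindent
{\sc Step 1} (\emph{Building the trap}). Let $\mathcal G:=\{R_T\le T^{-1/2}\}$. This set of paths has positive Wiener measure. On it, the density $D$ from the proof of Lemma \ref{le reversal} is bounded below by a positive constant depending only on $M$, $T$, $W$ and $d$. So $\P(\mathcal G)\ge p>0$, uniformly in $U$. On $\mathcal G$, the bound $W(x)\le C|x|^2$ gives $\cE_T\le M+C$.

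\smallskip\noindent
{\sc Step 2} (\emph{Staying in it}). We condition on $\cF_T$ and work on $\mathcal G$. The process $X_{T+\cdot}-X_T$ solves \eqref{eq with U} with the initial potential $V_T(X_T+\cdot)$. Its functional $Q$ at time $t-T$ is $\cE_t-\cE_T$.

Let $\zeta:=\inf\{t:|X_t|=1\}$. If $T<t\le\zeta$, the restarted process has met a bounded number of cubes, and in the original coordinates these cubes lie in $[-3,3]^d$. The constant family $\lceil C_Mt\rceil$ is therefore admissible. Proposition \ref{pr energy} with $\ve=\frac12$ gives
\begin{equation}\label{eq trap energy}
\cE_t\le C_M\sqrt t+\log\Xi_t\quad\text{on }\{t\le\zeta\},\qquad\text{with }\E[\Xi_t\,|\,\cF_T]\le1 .
\end{equation}
Let $t_j:=j^{1/4}$, so that $h_j:=t_{j+1}-t_j\le t_j^{-3}$. Let $\mathcal G'$ be the event on which $\Xi_{t_j}\le j^2$ for all $j>T^4$, and $|B_t-B_{t_j}|\le h_j^{1/3}$ for all $j\ge T^4$ and $t\in[t_j,t_{j+1}]$. By Markov's inequality and Lemma \ref{le brownian}$(b)$, $\P(\mathcal G'\,|\,\cF_T)\ge\frac12$ when $T$ is large.

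Consider a trajectory in $\mathcal G\cap\mathcal G'$, and let $T\le t_j\le t\le\min(t_{j+1},\zeta)$. On the unit ball, $|\nabla V_s|\le C_Mt$ and $|\partial_sV_s|\le C$ for $s\le t$. Hence $|X_t-X_{t_j}|\le C_M/t$ and $|\cE_t-\cE_{t_j}|\le C_M$. With \eqref{eq trap energy}, or with Step 1 if $t_j=T$, we obtain for $T$ large
\[
e_t=\cE_t-U(X_t)\le C_M\sqrt t\le t^{2/3},\qquad T\le t\le\zeta .
\]
By Lemma \ref{le local}$(b)$, $|X_t|\le T^{-1/2}+\mathfrak S(T)$ for all these $t$. By Lemma \ref{le local}$(c)$, we can choose $T$ such that this bound is smaller than one. Then $\zeta=\infty$ on $\mathcal G\cap\mathcal G'$, an event of probability at least $p/2$.
\end{proof}

We return to $U=0$. A particle that visited new cubes at a positive rate would have infinitely many chances of being trapped.

\begin{Proposition}\label{pr range}
Under \HYP{S}, $N_t=o(t)$ almost surely.
\end{Proposition}

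\begin{proof}
Fix an integer $M\ge1$. Call a site $c$ \emph{light} if $S_c<\infty$ and $F_{S_c}(c)\le M$. Let $\mathcal B$ be the event that $X$ is bounded. The martingale $\pi_t:=\P(\mathcal B\,|\,\cF_t)$ has a continuous version, which converges almost surely to $\mathbf 1_{\mathcal B}$.

Given $\cF_{S_c}$, the process $X_{S_c+\cdot}-X_{S_c}$ solves \eqref{eq with U} with
\[
U=V_{S_c}(X_{S_c}+\cdot)-S_cW_\infty .
\]
If $c$ is light, \eqref{eq field F} gives $\|U\|_{C^k([-3,3]^d)}\le CM$, because $X_{S_c}\in K_c$. By Lemma \ref{le trap}, $\pi_{S_c}\ge p_{CM}$ for every light site $c$, almost surely.

Now $S_c\to\infty$ as $|c|\to\infty$. On $\mathcal B^c$ we have $\pi_t\to0$, so there are finitely many light sites. The same is obviously true on $\mathcal B$.

If $S_c\le t$ and $c$ is not light, then $F_t(c)>M$. By \eqref{eq sum F}, there are at most $Ct/M$ such sites. Thus $\limsup_tN_t/t\le C/M$ almost surely, and $M$ is arbitrary.
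\end{proof}

\section{Convergence to a random point}\label{se proofs}

\subsection{Proof of Theorem \ref{th conv}}

{\sc Step 1} (\emph{The range grows slowly}). We show that, almost surely,
\begin{equation}\label{eq slow}
R_t=O(t^\eta)\qquad\text{for every }\eta>0 .
\end{equation}

If $\rho=0$ and \HYP{S} holds, Propositions \ref{pr pathwise}$(c)$ and \ref{pr range} give $e_t=o(t)$. If $\rho>0$, we use Proposition \ref{pr pathwise}$(a)$ with $\eta<\rho$. By \eqref{eq close},
\[
e_t=t^{-\rho}\cE_t=O(t^{1+\eta-\rho}+\log t)=o(t).
\]
In both cases, Lemma \ref{le local}$(a)$ shows that $|X_{t'}-X_t|\le1$ for large $t$ and all $t'\in[t,2t]$. Hence $R_t=O(\log t)$.

If $\rho=0$ and \HYP{C} holds, Proposition \ref{pr pathwise}$(a)$ gives $e_t\le t^{1+\eta}$ for large $t$. Moreover $\fr(u)\le1+(u/c)^{1/\alpha}$. By Lemma \ref{le local}$(a)$, $|X_{t'}-X_t|=O(t^{\eta/\alpha})$ uniformly in $t'\in[t,2t]$. Summing over dyadic intervals, we get $R_t=O(t^{\eta/\alpha})$. Since $\eta$ is arbitrary, \eqref{eq slow} follows.

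\smallskip\noindent
{\sc Step 2} (\emph{Conclusion}). By \eqref{eq slow} and Proposition \ref{pr pathwise}$(b)$, $Q_t^+=O(t^\eta)$ for every $\eta>0$. Then \eqref{eq close} gives $e_t=O(t^\eta)$ for every $\eta>0$, which is \eqref{eq th energy}. In particular, $e_t\le t^{2/3}$ for large $t$. By Lemma \ref{le local}$(b)$ and $(c)$,
\[
\sup_{T'\ge T}|X_{T'}-X_T|\le\mathfrak S(T)\longrightarrow0\quad\text{as }T\to\infty ,
\]
so $X_t$ converges. \hfill$\Box$

\begin{Remark}[Periodic potentials]\label{re periodic}
Let $W\ge0$ be smooth and $2\pi\Z^d$-periodic, vanishing exactly on $2\pi\Z^d$. Suppose that \HYP{F} holds with $|x|$ replaced by the distance to this lattice. Then $X_t$ converges almost surely, for every $\rho\ge0$.

Indeed, for $t\ge1$, the function $V_t(X_t+\cdot)$ lies in the ball of radius $A=\lceil C_kt^{1+\rho}\rceil$ of periodic $C^k$ functions. As in \eqref{eq entropy}, this ball has an $A^{-2}$-net in $C^2$ with at most $\exp(C_\ve A^\ve)$ elements, and the closest element $G$ satisfies $\cR_G\le C$. Summing Lemma \ref{le reversal} over the net gives $\E[e^{Q_t}]\le\exp(C_\ve A^\ve)$. Lemma \ref{le poly} and \eqref{eq close} only use regularity and $W\ge W(0)=0$. With the Borel--Cantelli lemma, they give $e_t=O(t^\eta)$ for every $\eta>0$. Lemma \ref{le local} holds for the distance of the torus, so the projection of $X$ on the torus converges. Since $X$ is continuous, it converges too. This extends the case $W=1-\cos$ of \cite{Gau}.
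\end{Remark}

\subsection{Proof of Theorem \ref{th rate}}

$i)$ We have $\fr(u)\le Cu^{1/p}$ for small $u$. By \eqref{eq th energy} and Lemma \ref{le local}$(a)$, $|X_{t'}-X_t|=O(t^{-(1-\eta)/p})$ uniformly in $t'\in[t,2t]$, for every $\eta\in(0,1)$. It remains to sum over the intervals $[2^jt,2^{j+1}t]$, $j\ge0$.

\smallskip\noindent
$ii)$ Put $Z_t:=X_t-X_\infty$. In view of $i)$, it is enough to show that the event $\{|Z_t|=O(t^{-\theta})\}$ is negligible for each $\theta\in(\frac1p,\frac1{p-1})$. The bound $|\nabla W(x)|\le C|x|^{p-1}$ extends to bounded sets, so on this event
\[
|\nabla V_t(X_t)|=O\Big(\int_0^t(|Z_t|+|Z_s|)^{p-1}\ud s\Big)=O\big(t^{1-\theta(p-1)}\big).
\]
Let $h_n:=n^{-2\theta}$. Since $\theta p>1$, equation \eqref{eq main} gives
\[
\sqrt2\,|B_{n+h_n}-B_n|\le|Z_{n+h_n}|+|Z_n|+O\big(h_n\,n^{1-\theta(p-1)}\big)=O(n^{-\theta}).
\]
But the vectors $n^\theta(B_{n+h_n}-B_n)$, $n\ge1$, are independent and standard Gaussian, so they are almost surely unbounded. \hfill$\Box$

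\subsection{Proof of Theorem \ref{th fluct}}

For a path $f$, write $\bar f_t:=\frac1t\int_0^tf_s\,\ud s$. As before, $Z_t=X_t-X_\infty$.

\smallskip\noindent
{\sc Step 1} (\emph{The frozen process}). The process $Y$ is obtained by freezing $\nu_t$ at its limit and linearising the force. Let $v$ be a unit eigenvector of $H$ with eigenvalue $\lambda$. Then
\[
v\cdot Y_t=\sqrt2\,e^{-\lambda t^2/2}\int_0^te^{\lambda s^2/2}\,\ud(v\cdot B_s),
\]
and these processes are independent along an orthonormal basis of eigenvectors. The variance of $v\cdot Y_t$ is equivalent to $1/(\lambda t)$, so $\sqrt t\,Y_t$ converges in law to $\mathcal N(0,H^{-1})$. The stochastic integral is a time-changed Brownian motion, and the iterated logarithm of its clock is equivalent to $2\log t$. The law of the iterated logarithm gives
\[
\limsup_{t\to\infty}\sqrt{t/\log t}\;\,v\cdot Y_t=2/\sqrt\lambda\qquad\P\text{-a.s.}
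\]
The same holds for $-v$, so $Y_t\to0$. Dividing the equation of $Y$ by $t$ and integrating by parts, we find
\[
H\int_1^tY_s\,\ud s=\sqrt2\int_1^t\frac{\ud B_s}s-\frac{Y_t}t+Y_1-\int_1^t\frac{Y_s}{s^2}\,\ud s .
\]
The right-hand side converges almost surely. Hence $t\,\bar Y_t=O(1)$.

\smallskip\noindent
{\sc Step 2} (\emph{Synchronous coupling}). Fix $\eta\in(0,1)$. Theorem \ref{th rate} with $p=2$ gives $|Z_t|^2=O(t^{-1+\eta})$. Since $|\nabla W(x)-Hx|\le C|x|^2$,
\[
\nabla V_t(X_t)=\int_0^t\nabla W(Z_t-Z_s)\,\ud s=tH(Z_t-\bar Z_t)+O(t^\eta).
\]
The processes $X$ and $Y$ are driven by the same noise, so $J:=Z-Y$ is continuously differentiable. By Step 1,
\[
J'_t=-tH(J_t-\bar J_t)+O(t^\eta).
\]
Put $f:=J-\bar J$. Then $\bar J'_t=f_t/t$ and
\[
f'_t=-\Big(tH+\frac1tI_d\Big)f_t+O(t^\eta).
\]
As $H$ is positive definite, variation of constants gives $|f_t|=O(t^{-1+\eta})$. Moreover $J_t\to0$, so $\bar J_t\to0$ and
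\[
\bar J_t=-\int_t^\infty\frac{f_s}s\,\ud s=O(t^{-1+\eta}).
\]
Therefore $J_t=O(t^{-1+\eta})$, which is the first claim. Taking $\eta<\frac12$, the other claims follow from Step 1. \hfill$\Box$

\appendix
\section{Appendix}

\subsection{The pseudo-Gr\"onwall inequality}

The lemma below is the one of \cite{CP}, where $\rho\in(0,1)$. Starting at time one makes it valid for every $\rho\ge0$.

\begin{Lemma}\label{le gronwall}
Let $\rho\ge0$. Let $g\ge0$ be continuous on $(0,\infty)$ and integrable near $0$, and let $\psi$ be continuous on $[1,\infty)$. If \eqref{eq pg intro} holds for all $t\ge1$, then
\[
g(t)\le\psi(t)+\rho\,t^{\rho-1}\Big(\int_0^1g(s)\,\ud s+\int_1^ts^{-\rho}\psi(s)\,\ud s\Big),\qquad t\ge1 .
\]
\end{Lemma}

\begin{proof}
By \eqref{eq pg intro}, the derivative of $t^{-\rho}\int_0^tg(s)\ud s$ is at most $t^{-\rho}\psi(t)$. Integrate from $1$ to $t$ and substitute the result in \eqref{eq pg intro}.
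\end{proof}

\subsection{Oscillations of Brownian motion}

\begin{Lemma}\label{le brownian}
\begin{enumerate}[(a)]
\item Let $m$ be as in the proof of Proposition \ref{pr speed}. For $t\ge1$ and $\lambda\ge1$, $\E[e^{\lambda m(B)}]\le e^{C\lambda^2t}$.
\item Let $q\ge2$, $t_j=j^{1/q}$ and $h_j=t_{j+1}-t_j$. Then
\[
\sum_{j\ge1}\P\Big(\sup_{t_j\le t\le t_{j+1}}|B_t-B_{t_j}|>h_j^{1/3}\Big)<\infty .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
$(a)$ Let $\sigma_0=0$ and $\sigma_{i+1}:=\inf\{s>\sigma_i:|B_s-B_{\sigma_i}|=\frac14\}$. If $u<v$ and $|B_v-B_u|\ge\frac12$, then $(u,v]$ contains some $\sigma_i$. Thus $m(B)\ge j$ implies $\sigma_j\le t$.

By time $\sigma_1$, one of the $2d$ processes $\pm B^l$ has reached $1/(4\sqrt d)$. Hence, for $\mu>0$,
\[
\E[e^{-\mu\sigma_1}]\le2d\exp\big(-\sqrt{2\mu}/(4\sqrt d)\big).
\]
Choose $\mu\le C\lambda^2$ such that the right-hand side equals $e^{-\lambda-1}$. The increments of $(\sigma_i)$ are independent and identically distributed, so $\P(m(B)\ge j)\le e^{\mu t}e^{-(\lambda+1)j}$. Therefore $\E[e^{\lambda m(B)}]\le2e^{\mu t}$.

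\smallskip\noindent
$(b)$ By the reflection principle, the $j$-th term is at most $4d\exp(-h_j^{-1/3}/(2d))$, and $h_j\le j^{-1/2}$.
\end{proof}

\end{document}
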